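\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\H}{\mathbb{H}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sl}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ind}{\operatorname{Ind}}
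\newcommand{\new}{\mathrm{new}}

\begin{document}

\title[Heegner points and crossing probabilities]{Heegner points, elliptic logarithms and crossing probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cardy's formula gives the probability that critical percolation crosses a rectangle of aspect ratio $r$. We prove that this number is transcendental whenever $r^2$ is rational and $r\neq 1$, and that the probabilities for $r=\sqrt n$, with $n$ running through all large integers, are linearly independent over $\Qbar$. Up to a period, these numbers are elliptic logarithms of CM points. We show that every modular parametrization of an elliptic curve takes CM points of large and pairwise inequivalent discriminants to linearly independent points. The bound on the discriminants does not depend on the number of points, and there is no hypothesis on the class groups. The proof combines a sieve for N\'eron-Tate heights with the Gross-Zagier formula of Yuan, Zhang and Zhang, and the subconvexity theorem of Michel and Venkatesh.
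\end{abstract}

\maketitle

\section{Introduction and Statement of Results}\label{sect:intro}

Integrals of weight 2 cusp forms, evaluated at imaginary quadratic points, are a basic source of algebraic points on elliptic curves. One such integral also has a probabilistic meaning. Consider critical site percolation on a fine triangular lattice, and let $\Pi(r)$ be the limit, as the mesh tends to zero, of the probability that an open path joins the two vertical sides of the rectangle $[0,r]\times[0,1]$. In 1992, Cardy \cite{Ca} predicted a hypergeometric formula for $\Pi(r)$, and Smirnov \cite{Sm} proved it in 2001. Ziff \cite{Zi} (see also Kleban and Zagier \cite{KZ}) showed that it can be written as
\begin{equation}\label{cardy}
\Pi(r)=\int_r^\infty \eta(iy)^4\,dy\Big/\int_0^\infty \eta(iy)^4\,dy,
\end{equation}
where $\eta(\tau):=q^{1/24}\prod_{n\geq 1}(1-q^n)$ and $q:=e^{2\pi i\tau}$.

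Duality gives $\Pi(r)+\Pi(1/r)=1$, and so $\Pi(1)=1/2$. We study the arithmetic nature of the other values. Rectangles whose corners lie on the triangular or the square lattice have $r^2\in\Q$, and for such $r$ we obtain a complete answer.

\begin{theorem}\label{thm:trans}
If $r>0$ and $r\neq 1$, then the following are true:
\begin{enumerate}
\item If $r^2$ is rational, then $\Pi(r)$ is transcendental.
\item If $\Pi(r)$ is rational, then $r$ is transcendental.
\end{enumerate}
\end{theorem}

These transcendental numbers satisfy linear relations other than duality. For example, we shall see in Section \ref{sect:ex} that
\begin{equation}\label{exotic}
\Pi(\sqrt 2)+\Pi(2)=\tfrac12 .
\end{equation}
The next theorem implies that the relations among $1$ and the numbers $\Pi(\sqrt n)$ form a finite dimensional space.

\begin{theorem}\label{thm:indep}
There is an $n_0$ such that $1$ and the numbers $\Pi(\sqrt n)$, for all integers $n\geq n_0$, are linearly independent over $\Qbar$.
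\end{theorem}

\begin{remark}
For prime aspect ratios there are no exceptions: the numbers $1,\Pi(2),\Pi(3),\Pi(5),\Pi(7),\dots$ are linearly independent over $\Qbar$ (see Section \ref{sect:primes}).
\end{remark}

Theorem \ref{thm:indep} is an instance of a general problem. Let $E/\Q$ be an elliptic curve of conductor $N$ with newform $f=\sum_{n\geq1}a_nq^n$, and let
\[
\varphi:X_0(N)\longrightarrow E
\]
be a modular parametrization defined over $\Q$, with $\varphi(\infty)=O$. A {\it CM point} is the class of an imaginary quadratic $\tau$ in the upper half plane $\H$, and its {\it discriminant} is the discriminant of the order of the lattice $\Z\tau+\Z$. The problem is to decide when the images of CM points are linearly independent in $E(\Qbar)$.

Nekov\'a\v{r} and Schappacher \cite{NS} proved that only finitely many Heegner points are torsion, and Buium and Poonen \cite{BP} extended this to the intersection of the CM points with any subgroup of finite rank. For $E$ without complex multiplication, Rosen and Silverman \cite{RS} proved that Heegner points attached to distinct imaginary quadratic fields are independent if the odd parts of the class numbers are large. It is not known that this hypothesis holds for all but finitely many fields. K\"uhne \cite{Ku}, and in greater generality Pila and Tsimerman \cite{PT}, obtained independence theorems without it, but their lower bounds for the discriminants depend on the number of points. None of these results controls the relations of arbitrary length in a family which contains a point for every imaginary quadratic field, and this is what Theorem \ref{thm:indep} requires.

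We remove both restrictions. Call two discriminants {\it equivalent} if their quotient is the square of a unit of $\Z[1/2N]$. In particular, distinct discriminants with conductors prime to $2N$ are inequivalent.

\begin{theorem}\label{thm:cm}
There is a constant $C=C(\varphi)$ with the following property. Let $k\geq 1$, and let $x_1,\dots,x_k$ be CM points on $X_0(N)$ whose discriminants are pairwise inequivalent and exceed $C$ in absolute value. Then $\varphi(x_1),\dots,\varphi(x_k)$ are linearly independent over $\Z$.
\end{theorem}

\begin{remark}
One cannot replace ``inequivalent'' by ``distinct''. The Fricke involution takes $\sqrt{-n}$, of discriminant $-4n$, to a point of discriminant $-4nN^2$, and the two images agree up to sign and torsion. For a fixed number of points, the theorem of \cite{PT} also applies to points of equal discriminant, about which we say nothing.
\end{remark}

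\begin{remark}
The constants $C$ and $n_0$ given by our proof are ineffective, since we use Siegel's theorem. We do not determine the relations among all of the $\Pi(r)$ with $r^2\in\Q$. For algebraic $r$ with $r^2\notin\Q$, we prove only that $\Pi(r)$ is irrational.
\end{remark}

We now describe the proofs. The image of a CM point of discriminant $D$ is a sum of eigenvectors for ring class characters, and these are orthogonal for the N\'eron-Tate pairing. To prove Theorem \ref{thm:cm}, we look for a character which occurs in one point of a given relation and in none of the others. In Section \ref{sect:new} we show that the characters which are primitive away from $2N$ carry a total height $\gg \log|D|/(\log\log|D|)^5$. The imprimitive characters are removed one prime at a time. For small primes we compare heights with degrees of morphisms, as in the method of Manin and Demjanenko (see \S5.2 of \cite{Se}), and for large primes we use the Hecke relations. In Section \ref{sect:comp} we show that a single character carries a height $\ll|D|^{-\delta}$. Such a comparison of a total mass with subconvex bounds for its parts goes back to Michel and Venkatesh \cite{MV1}. It follows that some primitive character $\chi$ with $\chi^4\neq1$ occurs, and such a character determines both the field and the conductor away from $2N$.

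In Section \ref{sect:cardy} we identify $\Pi(r)$, up to a period, with an elliptic logarithm on a curve parametrized by $X_0(36)$. The relation of Cardy's formula to this equianharmonic curve is well known (see Maier \cite{Mai}). As in the work of Bruinier and Ono \cite{BO} on the coefficients of harmonic Maass forms, a transcendence theorem then reduces our questions to the non-vanishing of Heegner divisors in a Jacobian. To rule out exceptions in Theorem \ref{thm:trans} we use a $2$-adic argument. Section \ref{sect:ex} contains examples.

\section{Preliminaries}\label{sect:prel}

We fix $E$, $N$, $f$ and $\varphi$ as in the introduction. All implied constants may depend on $\varphi$, and on $\eps>0$ when it appears. We write $G_F$ for the absolute Galois group of a number field $F$.

\subsection{Heights}
Let $h$ be the absolute logarithmic Weil height, and let $\hat h$ be the N\'eron-Tate height on $E$ attached to the divisor $(O)$. We put
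\[
V:=E(\Qbar)\otimes_\Z\C .
\]
Then $\hat h$ extends to a positive definite Hermitian form $\|\cdot\|^2$ on $V$ which is invariant under $G_\Q$. We need three known facts.

Firstly, if $j$ is a singular modulus of discriminant $D$, then (see Section 4 of \cite{BHK})
\begin{equation}\label{H1}
h(j)\gg \log|D|\qquad\text{for $|D|$ sufficiently large.}
\end{equation}
Secondly, if two elliptic curves over $\Qbar$ with invariants $j$ and $j'$ are linked by an isogeny of degree $n$, then (see Theorem 1.1 of \cite{Pa})
\begin{equation}\label{H2}
|h(j)-h(j')|\ll 1+\log n .
\end{equation}
Thirdly, let $X$ be a smooth projective curve over $\Qbar$, let $j$ be a non-constant function on $X$, and let $\psi:X\to E$ be a morphism. By N\'eron's theorem on heights attached to divisors of degree zero (see Theorem B.5.9 of \cite{HS}), for $y\in X(\Qbar)$ we have
\begin{equation}\label{H3}
\hat h(\psi(y))=\frac{\deg\psi}{\deg j}\,h(j(y))+O_{X,j,\psi}\Big(1+\sqrt{h(j(y))}\Big).
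\end{equation}
If $\omega$ is a non-zero invariant differential on $E$, then $\deg\psi$ is a fixed multiple of $\int_X\psi^*\omega\wedge\psi^*\bar\omega$. Hence the degree is a quadratic form in $\psi$, and \eqref{H3} extends to $\Q$-linear combinations of morphisms.

\subsection{CM points and lattices}
A non-cuspidal point of $X_0(N)(\C)$ is the homothety class of a pair of lattices $x=(\Lambda,\Lambda')$ with $\Lambda\subset\Lambda'$ and $\Lambda'/\Lambda\cong\Z/N\Z$. The point $\tau\in\H$ corresponds to $(\Z\tau+\Z,\ \Z\tau+\frac1N\Z)$. Let $K\subset\C$ be an imaginary quadratic field with discriminant $d_K$ and quadratic character $\epsilon_K$. We let $\calL_K$ be the set of such pairs which are contained in $K$, taken modulo $\Q^\times$. Every CM point is represented by an element of some $\calL_K$.

For $x\in\calL_K$, the order of $\Lambda$ has the form $\calO_t:=\Z+t\calO_K$. We call $t=t(x)$ the {\it conductor} of $x$, and we put $D(x):=d_Kt^2$ and $j(x):=j(\Lambda)$. We let $P(x)\in V$ be the image of $\varphi(x)$.

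The group $\hat K^\times$ of finite ideles acts on $\calL_K$, and through the Artin map it acts on $V_K:=E(K^{ab})\otimes\C$. With a suitable normalization of this map, the main theorem of complex multiplication says that $P(x)\in V_K$ and
\begin{equation}\label{reciprocity}
s\cdot P(x)=P(sx)\qquad (s\in\hat K^\times).
\end{equation}
The order $\calO_{Nt}=\Z+N\calO_t$ preserves both $\Lambda$ and $\Lambda'$. Therefore we have an orthogonal decomposition into eigenvectors
\[
P(x)=\sum_\chi P(x)_\chi ,
\]
where $\chi$ runs through the characters of $\Pic(\calO_{Nt})$. We also regard these ring class characters as characters of $G_K$. Complex conjugation takes $\chi$ to $\chi^{-1}$.

\subsection{The Hecke relations}
For a prime $p$ and $e\geq0$, we put
\[
U_p^e:=(\Z_p+p^e\calO_{K,p})^\times\subset\hat K^\times .
\]
If $e=v_p(t)$, then this is the stabilizer of $\Lambda_p$ in $K_p^\times$.

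Suppose that $p\nmid N$, so that $\Lambda_p=\Lambda'_p$. The {\it $p$-neighbors} of $x$ are the $p+1$ elements of $\calL_K$ obtained by replacing this local lattice by one which contains it with index $p$. They correspond to the neighbors of a vertex in the tree of $\PGL_2(\Q_p)$. Since $f$ is an eigenform, we have
\begin{equation}\label{hecke}
\sum_{y\ \text{a $p$-neighbor of}\ x}P(y)=a_pP(x).
\end{equation}
Now suppose also that $e=v_p(t)\geq1$. Then $x$ has a $p$-neighbor $x^{(p)}$ of conductor $t/p$, given by the lattice $\calO_{t/p}\Lambda$. The group $U_p^{e-1}$ fixes $x^{(p)}$. Hence the orbit of $x$ under this group consists of
\[
n_p:=[U_p^{e-1}:U_p^e]=\begin{cases}p,&\text{if $e\geq2$,}\\ p-\epsilon_K(p),&\text{if $e=1$}\end{cases}
\]
of the $p$-neighbors of $x^{(p)}$. Let $A_p$ be the operator on $V_K$ which averages over $U_p^{e-1}$. It depends only on $K$, $p$ and $e$. These operators are commuting orthogonal projections. By \eqref{reciprocity} and \eqref{hecke}, we have
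\begin{equation}\label{trace}
A_pP(x)=\frac1{n_p}\Big(a_pP(x^{(p)})-\sum_{y}P(y)\Big),
\end{equation}
where $y$ runs through the remaining $p+1-n_p\leq2$ neighbors of $x^{(p)}$.

\section{The new part of a CM point}\label{sect:new}

For $x\in\calL_K$, let $S(x)$ be the set of primes which divide $t=t(x)$ and do not divide $2N$. We say that a character $\chi$ is {\it new} for $x$ if it is non-trivial on $U_p^{v_p(t)-1}$ for every $p\in S(x)$. Then we have
\[
P^{\new}(x):=\prod_{p\in S(x)}(1-A_p)\,P(x)=\sum_{\chi\ \text{new}}P(x)_\chi .
\]
The goal of this section is the following lower bound, which is uniform in $K$.

\begin{theorem}\label{thm:new}
If $D=D(x)$ is sufficiently large in absolute value, then
\[
\|P^{\new}(x)\|^2\gg\frac{\log|D|}{(\log\log|D|)^5}.
\]
\end{theorem}

We first treat a fixed finite set of primes.

\begin{lemma}\label{lem:small}
Let $m$ be a square-free positive integer prime to $2N$. There is a $\kappa_m>0$ such that for all $K$, and all $x\in\calL_K$ with $m\mid t(x)$, we have
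\[
\Big\|\prod_{p\mid m}(1-A_p)P(x)\Big\|^2=\kappa_m\prod_{p\mid m}\Big(1-\frac1{n_p}\Big)\cdot h(j(x))+O_m\Big(1+\sqrt{h(j(x))}\Big).
\]
\end{lemma}

\begin{proof}
Let $(\Lambda_\tau,\Lambda'_\tau)$ be the pair attached to $\tau\in\H$. By means of the basis $(\tau,1)$, the lattices $\Lambda_{\tau,\ell}$ which contain $\Lambda_\tau$ with index $m$ are indexed by the elements $\ell$ of $\mathcal{P}:=\prod_{p\mid m}\P^1(\F_p)$. The maps
\[
\varphi_\ell(\tau):=\varphi(\Lambda_{\tau,\ell},\ \Lambda_{\tau,\ell}+\Lambda'_\tau)
\]
are morphisms $X\to E$ over $\Qbar$, where $X$ is the modular curve of $\Gamma_0(N)\cap\Gamma(m)$. The group $\Gamma_0(N)$ acts on $X$, and it permutes the $\varphi_\ell$ through its quotient $\prod_{p\mid m}\Sl_2(\F_p)$. For a function $c:\mathcal{P}\to\Q$, we put $\psi_c:=\sum_\ell c(\ell)\varphi_\ell$. Then $c\mapsto\deg\psi_c$ is a quadratic form which is invariant under this finite group.

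Let $\mathrm{St}_p$ be the space of functions $\P^1(\F_p)\to\Q$ with sum zero. Since $\Sl_2(\F_p)$ is doubly transitive on $\P^1(\F_p)$, the representation $\mathrm{St}:=\bigotimes_{p\mid m}\mathrm{St}_p$ is absolutely irreducible. Consequently, there is a $\kappa\geq0$ such that
\[
\deg\psi_c=\kappa\sum_\ell c(\ell)^2\qquad(c\in\mathrm{St}).
\]
To see that $\kappa>0$, let $\ell_p$ correspond to the lattice $\Z\tau+\frac1p\Z$, and take $c=\bigotimes_p\big(\mathbf 1_{\ell_p}-\frac1{p+1}\big)$. The Hecke relations give
\[
\psi_c(\tau)=\sum_{k\mid m}\ \prod_{p\mid k}\frac{-a_p}{p+1}\cdot\varphi(m\tau/k).
\]
The functions $f(m\tau/k)$ are linearly independent, and the term $k=1$ has coefficient $1$. Hence $\psi_c^*\omega\neq0$, and so $\kappa>0$.

Now let $x_0$ be obtained from $x$ by applying $x\mapsto x^{(p)}$ for every $p\mid m$, and let $\tau_0\in\H$ represent it. By \eqref{reciprocity}, we have $\prod_{p\mid m}(1-A_p)P(x)=\psi_c(\tau_0)$ with $c=\bigotimes_p c_p$. Here $c_p$ is the indicator function of a point, minus $1/n_p$ times the indicator function of a set of $n_p$ points containing it. Thus $c_p\in\mathrm{St}_p$ and $\sum_\ell c_p(\ell)^2=1-1/n_p$. Only finitely many functions $c$ arise for a given $m$. The lemma follows from \eqref{H3}, since $h(j(x_0))=h(j(x))+O_m(1)$ by \eqref{H2}.
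\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:new}]
For $p\in S(x)$, we put
\[
w_p:=\frac{a_p^2}{n_p^2},\qquad W_p:=\frac{(|a_p|+2)^2}{n_p^2},
\]
and for every prime $p$ we put $g_p:=1+11/p$. Since $|a_p|\leq2\sqrt p$ and $n_p\geq p-1$, for $p\geq100$ we have
\begin{equation}\label{numerics}
W_p\leq\frac5p,\qquad W_p-w_p\leq\frac9{p^{3/2}},\qquad \frac{1+W_p}{1-w_p}\leq g_p .
\end{equation}
The product of $g_{p'}$ over the primes $p'\leq p$ is $O((\log p)^{11})$. Therefore we may fix an absolute constant $z\geq100$ for which
\begin{equation}\label{choicez}
\sum_{p\geq z}\frac9{p^{3/2}}\prod_{p'\leq p}g_{p'}\leq\frac14 .
\end{equation}

Let $m$ be the product of the primes in $S(x)$ which are less than $z$, and let $p_1<\dots<p_k$ be the other primes in $S(x)$. We put
\[
H:=\kappa_m\prod_{p\mid m}\Big(1-\frac1{n_p}\Big)\cdot h(j(x)).
\]
There are finitely many possibilities for $m$, and $n_p\geq2$ because $p$ is odd. Hence $H\asymp h(j(x))$, and \eqref{H1} gives $H\gg\log|D|$.

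We remove the primes $p_i$ starting with the largest. For $1\leq i\leq k+1$, we let
\[
B_i:=\prod_{l\geq i}(1-A_{p_l})\prod_{p\mid m}(1-A_p),\qquad \rho_i:=\prod_{l\geq i}(1-w_{p_l}),
\]
where the operators are those attached to $x$. We let $\calY_i$ be the set of $y\in\calL_K$ which agree with $x$ at all primes other than $p_1,\dots,p_{i-1}$. For $y\in\calY_{k+1}$, we put $\lambda(y):=\sum_l d_l\log p_l$, where $d_l$ is the distance between $x$ and $y$ in the tree at $p_l$. This is the logarithm of the degree of an isogeny between the corresponding curves. We shall prove by descending induction on $i$ that
\begin{equation}\label{induction}
\big|\,\|B_iP(y)\|^2-\rho_iH\,\big|\leq\rho_i\big(\alpha_i+\beta_i\lambda(y)\big)\qquad(y\in\calY_i).
\end{equation}
Here $\alpha_{k+1}:=c_1\sqrt H$ and $\beta_{k+1}:=c_1$ for a constant $c_1=c_1(\varphi)$, and
\begin{equation}\label{recursion}
\beta_i:=g_{p_i}\beta_{i+1},\qquad
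\alpha_i:=g_{p_i}\Big(\alpha_{i+1}+10\beta_{i+1}\frac{\log p_i}{p_i}+\frac{9H}{p_i^{3/2}}\Big).
\end{equation}

For $i=k+1$ and a suitable $c_1$, inequality \eqref{induction} follows from Lemma \ref{lem:small} applied to $y$, together with \eqref{H2}. Suppose that it holds for $i+1$. Let $p:=p_i$ and $y\in\calY_i$. Since $y$ agrees with $x$ at $p$, formula \eqref{trace} gives
\[
A_pB_{i+1}P(y)=v_0+v_1,\qquad v_0:=\frac{a_p}{n_p}B_{i+1}P(y^{(p)}),\qquad v_1:=-\frac1{n_p}\sum_{y'}B_{i+1}P(y'),
\]
with at most two terms in the sum. The points $y^{(p)}$ and $y'$ lie in $\calY_{i+1}$, and $\lambda$ is at most $\lambda(y)+2\log p$ at each of them. Put
\[
R:=\alpha_{i+1}+\beta_{i+1}\big(\lambda(y)+2\log p\big).
\]
The induction hypothesis shows that
\begin{align*}
\big|\,\|v_0\|^2-w_p\rho_{i+1}H\,\big|&\leq w_p\rho_{i+1}R,\\
2\|v_0\|\,\|v_1\|+\|v_1\|^2&\leq(W_p-w_p)\rho_{i+1}(H+R).
\end{align*}
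Adding these inequalities, we obtain
\[
\big|\,\|A_pB_{i+1}P(y)\|^2-w_p\rho_{i+1}H\,\big|\leq\rho_{i+1}\big(W_pR+(W_p-w_p)H\big).
\]
Since $A_p$ is an orthogonal projection, we have $\|B_iP(y)\|^2=\|B_{i+1}P(y)\|^2-\|A_pB_{i+1}P(y)\|^2$. Using the induction hypothesis for $y$ itself, we find that the left hand side of \eqref{induction} is at most
\[
\rho_{i+1}\Big((1+W_p)\big(\alpha_{i+1}+\beta_{i+1}\lambda(y)\big)+2W_p\beta_{i+1}\log p+(W_p-w_p)H\Big).
\]
As $\rho_{i+1}=\rho_i/(1-w_p)$, inequality \eqref{induction} for $i$ now follows from \eqref{numerics}.

Let $G:=\prod_{l}g_{p_l}$. Solving \eqref{recursion} and using \eqref{choicez}, we get
\[
\alpha_1\leq c_1G\Big(\sqrt H+10\sum_{l}\frac{\log p_l}{p_l}\Big)+\frac H4 .
\]
The $p_l$ are distinct primes dividing $D$. By Mertens' estimates, we have
\[
G\ll(\log\log|D|)^{11},\qquad \sum_l\frac{\log p_l}{p_l}\ll\log\log|D|,\qquad \rho_1\gg(\log\log|D|)^{-5}.
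\]
Since $H\gg\log|D|$, it follows that $\alpha_1\leq H/2$ when $|D|$ is large. Taking $i=1$ and $y=x$ in \eqref{induction}, we conclude that $\|P^{\new}(x)\|^2\geq\rho_1H/2$.
\end{proof}

\section{Derivatives of $L$-functions and linear independence}\label{sect:comp}

We now bound the individual components $P(x)_\chi$, and we deduce Theorem \ref{thm:cm}.

\subsection{The height of a component}
Let $\pi_p$ be the local representations of $\PGL_2(\Q_p)$ attached to $f$. They are tempered. We identify $K$ with $\Q^2$, so that $T_p:=K_p^\times/\Q_p^\times$ becomes a subgroup of $\PGL_2(\Q_p)$. We give $T_p$ the Haar measure for which the image of $U_p^0$ has volume $1$. For $x\in\calL_K$, let $\xi_p\in\pi_p$ be a unit vector fixed by the stabilizer of $(\Lambda_p,\Lambda_p')$. It is a translate of the newvector. For a ring class character $\chi$, we put
\[
I_p:=\frac{L(1,\epsilon_{K,p})\,L(1,\pi_p,\mathrm{ad})}{\zeta_p(2)\,L(\frac12,\pi_p,\chi_p)}
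\int_{T_p}\langle\pi_p(s)\xi_p,\xi_p\rangle\,\chi_p(s)\,ds .
\]
This equals $1$ when $p\nmid ND(x)$. The general form of the Gross-Zagier formula \cite{GZ}, due to Yuan, Zhang and Zhang (Theorem 1.2 of \cite{YZZ}), gives
\begin{equation}\label{yzz}
\|P(x)_\chi\|^2=c_\varphi\,\frac{L'(E/K,\chi,1)}{|d_K|^{1/2}L(1,\epsilon_K)^2}\prod_pI_p ,
\end{equation}
where $c_\varphi$ depends only on $\varphi$. The factor $|d_K|^{-1/2}$ converts our local measures into theirs.

\begin{proposition}\label{prop:small}
There is a $\delta>0$ such that $\|P(x)_\chi\|^2\ll|D(x)|^{-\delta}$ for all $K$, all $x\in\calL_K$, and all $\chi$.
\end{proposition}

\begin{proof}
Write $D=D(x)=d_Kt^2$. We first bound $I_p$. The quotient of local $L$-factors is bounded by an absolute constant. Since $\pi_p$ is tempered, Theorem 2 of \cite{CHH} implies that
\[
|\langle\pi_p(s)\xi_p,\xi_p\rangle|\ll(1+n)p^{-n/2},
\]
where $n$ is the distance between the vertices $\Lambda_p$ and $s\Lambda_p$ of the tree. The implied constant depends only on $N$.

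The vertices which are stable under $\calO_{K,p}$ form a set $\Sigma$, which is a point, an edge or a line. The $T_p$-orbit of $\Lambda_p$ consists of vertices at distance $e:=v_p(t)$ from $\Sigma$. Those with the same nearest point in $\Sigma$ as $\Lambda_p$ have distance $2i$ from $\Lambda_p$ for some $0\leq i\leq e$, and there are at most $p^i$ of them for each $i$. The others have distance $2e+l$ from $\Lambda_p$ for some $l\geq1$, and there are at most $2p^e$ of them for each $l$. The stabilizer of the vertex $\Lambda_p$ in $T_p$ has volume $[U_p^0:U_p^e]^{-1}\leq2p^{-e}$. Therefore we have
\[
|I_p|\ll p^{-e}\Big(\sum_{i=0}^e(1+2i)+\sum_{l\geq1}(1+2e+l)p^{-l/2}\Big)\ll(e+1)^2p^{-e}.
\]
Multiplying over $p\mid ND$ gives $\prod_p|I_p|\ll t^{-1}|D|^\eps$. By \eqref{yzz} and Siegel's bound $L(1,\epsilon_K)\gg|D|^{-\eps}$, we obtain
\[
\|P(x)_\chi\|^2\ll|D|^{-1/2+3\eps}\,|L'(E/K,\chi,1)| .
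\]

The entire function $L(E/K,\chi,s)$ is the Rankin-Selberg convolution of $f$ with a weight one theta series whose level divides $DN^2$. Its conductor is $O(D^2)$. By Theorems 1.1 and 1.2 of \cite{MV2}, there is an absolute $\delta'>0$ such that
\[
L(E/K,\chi,1+iu)\ll\big(D^2(1+|u|)^4\big)^{1/4-\delta'}\qquad(u\in\R).
\]
By the Phragm\'en-Lindel\"of principle and the functional equation, the bound $O(|D|^{1/2-2\delta'})$ holds on the disc $|s-1|\leq1/\log|D|$. Cauchy's formula now gives $L'(E/K,\chi,1)\ll|D|^{1/2-2\delta'}\log|D|$, and the proposition follows with $\delta=\delta'$.
\end{proof}

\begin{corollary}\label{cor:good}
If $|D(x)|$ is sufficiently large, then there is a character $\chi$ which is new for $x$, and for which $\chi^4\neq1$ and $P(x)_\chi\neq0$.
\end{corollary}

\begin{proof}
By genus theory, the group $\Pic(\calO_{Nt})$ has $O(|D|^\eps)$ characters with $\chi^2=1$. The number of characters with $\chi^4=1$ is at most the square of this number. By Proposition \ref{prop:small}, their total contribution to $\|P^{\new}(x)\|^2$ tends to zero as $|D|\to\infty$. By Theorem \ref{thm:new}, the quantity $\|P^{\new}(x)\|^2$ tends to infinity.
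\end{proof}

\subsection{Separation of CM points}
Let $t^*(x)$ be the largest divisor of $t(x)$ which is prime to $2N$. Two CM points have equivalent discriminants if and only if they have the same field and the same $t^*$. We say that a character $\chi$ of $G_K$ {\it occurs} in a vector $v\in V$ if the projection of $v$ to the $\chi$-eigenspace of $G_K$ is non-zero.

\begin{lemma}\label{lem:sep}
Let $x\in\calL_K$, and let $\chi$ be a ring class character of $K$ which is new for $x$ and satisfies $\chi^4\neq1$. Let $x'\in\calL_{K'}$. If $K'\neq K$, or if $t^*(x')<t^*(x)$, then $\chi$ does not occur in $P(x')$.
\end{lemma}

\begin{proof}
Suppose that $K'\neq K$, and that $\chi$ occurs in $P(x')$. The representation $\sigma:=\Ind_{G_K}^{G_\Q}\chi$ is irreducible, because $\chi\neq\chi^{-1}$. By Frobenius reciprocity, it is contained in the span of the $G_\Q$-orbit of $P(x')$. The group $G_{K'}$ acts on this span through an abelian quotient. Hence $\sigma$ is also induced from $G_{K'}$, and so $\sigma\otimes\epsilon_{K'}\cong\sigma$. Restricting to $G_K$, on which $\epsilon_{K'}$ is non-trivial, we find that $\chi\epsilon_{K'}=\chi^{-1}$. This contradicts $\chi^4\neq1$.

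If $K'=K$ and $t^*(x')<t^*(x)$, then there is a $p\in S(x)$ with $v_p(t(x'))\leq e-1$, where $e=v_p(t(x))$. The group $U_p^{e-1}$ fixes $P(x')$, while $\chi$ is non-trivial on it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cm}]
Choose $C$ so that Corollary \ref{cor:good} applies when $|D(x)|>C$. Suppose that $\sum_ic_iP(x_i)=0$ is a non-trivial relation. We may assume that all of the $c_i$ are non-zero, and that $t^*(x_1)\geq t^*(x_i)$ for all $i$. Let $\chi$ be the character which Corollary \ref{cor:good} provides for $x_1$. Since the discriminants are inequivalent, Lemma \ref{lem:sep} shows that $\chi$ does not occur in $P(x_i)$ for $i>1$. Therefore $c_1P(x_1)_\chi=0$, which is a contradiction.
\end{proof}

\section{Crossing probabilities as elliptic logarithms}\label{sect:cardy}

For the rest of the paper, $E$ is the curve
\[
E:\ \ Y^2=X^3-1728,
\]
which has complex multiplication by $\Q(\sqrt{-3})$.

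\subsection{The parametrization}
Weber's functions $\gamma_2:=E_4/\eta^8$ and $\gamma_3:=E_6/\eta^{12}$ satisfy $\gamma_2^3=j$ and $\gamma_3^2=j-1728$. They define a map
\[
\Phi:=(\gamma_2,\gamma_3):\H\longrightarrow E(\C)\setminus\{O\}.
\]
From $j'=-2\pi iE_4^2E_6/\eta^{24}$ we obtain
\begin{equation}\label{pullback}
\Phi^*(dX/Y)=-\tfrac{2\pi i}3\,\eta(\tau)^4\,d\tau .
\end{equation}
We have $\Phi(-1/\tau)=-\Phi(\tau)$ and $\Phi(\tau+1)=\zeta\Phi(\tau)$, where $\zeta\in\Aut(E)$ has order $6$. Hence $\Sl_2(\Z)$ acts on $\Phi$ through a character with values in $\Aut(E)$. This character is trivial on $\pm\Gamma(6)$, and for $k\in\Z$ we have
\begin{equation}\label{lower}
\Phi\big(\tau/(k\tau+1)\big)=\zeta^{-k}\Phi(\tau).
\end{equation}
It follows that $\varphi(\tau):=\Phi(6\tau)$ is a modular parametrization $X_0(36)\to E$ over $\Q$, with newform $f=\eta(6\tau)^4$. If $(\omega_1,\omega_2)$ is an oriented basis of a lattice $M$, then
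\begin{equation}\label{pair}
\Phi(\omega_1/\omega_2)=\varphi\big(\Z\omega_1+6\Z\omega_2,\ \Z\omega_1+\tfrac16\Z\omega_2\big).
\end{equation}

For $r>0$, we put $Q(r):=\Phi(ir)\in E(\R)$. This point is algebraic when $r^2\in\Q$.

\begin{proposition}\label{prop:log}
The following are true:
\begin{enumerate}
\item[(i)] There is a group isomorphism $E(\R)\to\R/\Z$ which takes $Q(r)$ to $\Pi(r)$ for every $r>0$.
\item[(ii)] If $Q(r_1),\dots,Q(r_k)$ are algebraic and linearly independent over $\Z$, then the numbers $1,\Pi(r_1),\dots,\Pi(r_k)$ are linearly independent over $\Qbar$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The group $E(\R)$ is connected, since $X^3-1728$ has only one real root. As $r$ decreases from $\infty$ to $0$, the point $Q(r)$ moves from $O$ to $O$ without meeting $O$ in between. By \eqref{pullback}, its velocity never vanishes. Hence it traverses $E(\R)$ exactly once. Therefore
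\[
\Omega:=\frac{2\pi}3\int_0^\infty\eta(iy)^4\,dy
\]
is the real period of $-dX/Y$, and \eqref{cardy} shows that $\Omega\,\Pi(r)$ is an elliptic logarithm of $Q(r)$.

(ii) By (i), the real numbers $\Omega,\Omega\Pi(r_1),\dots,\Omega\Pi(r_k)$ are linearly independent over $\Q$. Taking real and imaginary parts, we see that they are linearly independent over $\Q(\sqrt{-3})$. Masser \cite{Mas} proved that logarithms of algebraic points on a CM elliptic curve over $\Qbar$, if linearly independent over the CM field, are linearly independent over $\Qbar$. This gives the claim.
\end{proof}

\subsection{A $2$-adic obstruction to torsion}
Let $v$ be any valuation of $\Qbar$ with $v(2)=1$.

\begin{lemma}\label{lem:torsion}
Let $Q=(X,Y)\in E(\Qbar)$. If $v(X^3)\leq6$ and $X^3\neq1728$, then $Q$ has infinite order.
\end{lemma}

\begin{proof}
Put $J=J(Q):=X^3/1728$, so that $v(J)\leq0$ and $J\neq1$. The duplication formula reads
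\[
J(2Q)=\frac{J(J+8)^3}{64(J-1)^3}.
\]
We have $v(J+8)=v(J)\leq v(J-1)$, and so $v(J(2Q))\leq v(J)-6$. By induction, the sequence $v(J(2^nQ))$ is strictly decreasing.
\end{proof}

The next lemma is a special case of the theory of the canonical subgroup of Katz and Lubin. We give a direct proof.

\begin{lemma}\label{lem:isog}
Let $j$ and $j'$ be the invariants of two elliptic curves over $\Qbar$ which are linked by a cyclic isogeny of degree $2^k$, where $k\geq1$. If $v(j)>6$, then $v(j')<6$.
\end{lemma}

\begin{proof}
The function $u:=2^{12}\eta(2\tau)^{24}/\eta(\tau)^{24}$ is a coordinate on $X_0(2)$. It satisfies $j=(u+16)^3/u$, and passing to the dual isogeny replaces $u$ by $2^{12}/u$. The values of $u$ at the three $2$-isogenies from a given curve are the roots of $(u+16)^3-ju$. They have sum $-48$ and product $2^{12}$. Note that
\begin{equation}\label{val}
v(u)\geq6\quad\Longrightarrow\quad v(j)=12-v(u).
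\end{equation}

Factor the given isogeny into $k$ isogenies of degree $2$. We claim that each of them has $v(u)<6$. For the first one, this follows from \eqref{val}. Suppose that it holds for some step. Then the dual of this step gives a root $u_1$, belonging to the target curve, with $v(u_1)>6$. Since the isogeny is cyclic, the next step corresponds to one of the other two roots, say $u_2$. If $v(u_2)\geq6$, then the third root has negative valuation, and so does the sum of the three roots. This contradiction proves the claim. The dual of the last step has $v(u)>6$, and \eqref{val} gives $v(j')<6$.
\end{proof}

\begin{proposition}\label{prop:nontorsion}
If $r^2\in\Q$ and $r\neq1$, then $Q(r)$ has infinite order.
\end{proposition}

\begin{proof}
Write $r^2=a/b$ in lowest terms, and put $n:=ab>1$. Then $ir$ is a root of the primitive form $[b,0,a]$ of discriminant $-4n$. In particular, $j(ir)\neq1728$. One of the forms
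\[
[2,2,\tfrac{n+1}2],\quad [2,0,\tfrac n2],\quad [4,2,\tfrac{n+1}4],\quad [4,0,\tfrac n4],\quad [4,4,\tfrac n4+1],\quad [8,2,\tfrac{n+1}8],\quad [8,6,\tfrac{n+9}8]
\]
of discriminant $-4n$ is integral and primitive. Indeed, this is the case, respectively, when $n\equiv1,2\pmod4$, when $n\equiv3,4,0\pmod8$, and when $n\equiv7,15\pmod{16}$. Call this form $[2^k,B,C]$, and let $\tau\in\H$ be its root. Then $2^k\tau$ is a root of $[1,B,2^kC]$. Hence $j(\tau)$ and $j(2^k\tau)$ are singular moduli of discriminant $-4n$, and both are conjugate to $j(ir)$ over $\Q$. By Lemma \ref{lem:isog}, one of them has valuation at most $6$. Lemma \ref{lem:torsion} now shows that a Galois conjugate of $Q(r)$ has infinite order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trans}]
Part (1) follows from Propositions \ref{prop:nontorsion} and \ref{prop:log} (ii). If $\Pi(r)$ is rational, then $Q(r)$ is a torsion point by Proposition \ref{prop:log} (i), and so $j(ir)$ is algebraic. If $r$ were algebraic, then $ir$ would be imaginary quadratic by Schneider's theorem \cite{Sch}. This means that $r^2\in\Q$, contrary to Proposition \ref{prop:nontorsion}.
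\end{proof}

\subsection{Proof of Theorem \ref{thm:indep}}
The points $Q(\sqrt n)$ come from CM points whose discriminants may be equivalent, and so we must also separate them at $2$ and $3$. Let $d\geq1$ be square-free, and let $K=\Q(\sqrt{-d})$.

\begin{lemma}\label{lem:23}
Let $b$ and $c$ be positive integers. If $v_p(c)<v_p(b)$ for $p=2$ or $p=3$, then no character of $G_K$ occurs in both $Q(b\sqrt d)$ and $Q(c\sqrt d)$.
\end{lemma}

\begin{proof}
Put $e:=v_p(b)\geq1$, and consider the ideles $s_l:=1+lp^e\sqrt{-d}\in K_p^\times$ for $0\leq l<p$. Let $a\in\{b,c\}$, and put $\tau:=a\sqrt{-d}$ and $M:=\Z\tau+\Z$. Let $x=(\Lambda,\Lambda')$ be the pair which \eqref{pair} attaches to the basis $(\tau,1)$. Multiplication by $s_l$ is an automorphism of $M_p$, and modulo $pM_p$ it is given by
\[
\tau\mapsto\tau,\qquad 1\mapsto1+(lp^e/a)\tau .
\]
The lattices $\Lambda_p$ and $p\Lambda'_p$ lie between $pM_p$ and $M_p$, and so their images depend only on this reduction. Choose $k\in\Z$ with $k\equiv lp^e/a\pmod p$ and $k\equiv0\pmod{6/p}$. Then $s_lx$ is the pair attached to the basis $(\tau,k\tau+1)$. By \eqref{reciprocity} and \eqref{lower}, we have
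\[
s_l\cdot Q(a\sqrt d)=\zeta^{-k}Q(a\sqrt d).
\]
If $a=c$, then $6\mid k$. If $a=b$, then $\zeta^{-k}$ runs through the $p$-th roots of unity as $l$ varies. Consequently, we have
\[
s_l\cdot Q(c\sqrt d)=Q(c\sqrt d),\qquad\sum_{l=0}^{p-1}s_l\cdot Q(b\sqrt d)=0 .
\]
A character $\chi$ occurring in both points would satisfy $\chi(s_l)=1$ for all $l$, and also $\sum_l\chi(s_l)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:indep}]
Write $n=db^2$ with $d$ square-free. We have $Q(\sqrt n)=\varphi(x_n)$, where $x_n=\sqrt{-n}/6$ has discriminant $-144n/\gcd(36,n)^2$. Its field is $\Q(\sqrt{-d})$, and $t^*(x_n)$ is the part of $b$ which is prime to $6$. Choose $n_0$ so that Corollary \ref{cor:good} applies to $x_n$ for all $n\geq n_0$. By Proposition \ref{prop:log} (ii), it suffices to show that the points $Q(\sqrt n)$ with $n\geq n_0$ are linearly independent over $\Z$.

Suppose that there is a non-trivial relation. Among the $n$ which appear in it with a non-zero coefficient, choose one for which the triple $(t^*(x_n),v_2(b),v_3(b))$ is largest in the lexicographic order. Let $\chi$ be the character which Corollary \ref{cor:good} provides for $x_n$, and let $n'=d'c^2$ be any other integer which appears. If $d'\neq d$, or if $t^*(x_{n'})<t^*(x_n)$, then $\chi$ does not occur in $Q(\sqrt{n'})$ by Lemma \ref{lem:sep}. Otherwise we have $v_p(c)<v_p(b)$ for $p=2$ or $p=3$, and the same conclusion follows from Lemma \ref{lem:23}. Hence $\chi$ occurs in exactly one term of the relation, which is impossible.
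\end{proof}

\section{Examples}\label{sect:ex}

\subsection{A relation between two imaginary quadratic fields}
The classical values $j(i)=12^3$, $j(i\sqrt2)=20^3$ and $j(2i)=66^3$, together with the positivity of $\gamma_3(ir)$ for $r>1$, give
\[
Q(1)=(12,0),\qquad Q(\sqrt2)=(20,\,56\sqrt2),\qquad Q(2)=(66,\,378\sqrt2).
\]
These three points lie on the line $Y=7\sqrt2\,(X-12)$, and so their sum is $O$. By Proposition \ref{prop:log} (i), the number $\Pi(1)+\Pi(\sqrt2)+\Pi(2)$ is an integer. It lies strictly between $1/2$ and $3/2$, because $\Pi$ is decreasing and $\Pi(1)=1/2$. This proves \eqref{exotic}. Numerically, we have $\Pi(\sqrt2)\approx0.32435$ and $\Pi(2)\approx0.17565$. Both numbers are transcendental by Theorem \ref{thm:trans}.

\subsection{Prime aspect ratios}\label{sect:primes}
Here we show that $1$ and the numbers $\Pi(p)$, for all primes $p$, are linearly independent over $\Qbar$. By Proposition \ref{prop:log} (ii), it suffices to consider a relation $\sum_pc_pQ(p)=0$ in $V$ with $c_p\in\Z$. All of these points belong to the field $K=\Q(i)$.

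Let $p\geq5$, and let $A_p$ be the average over $U_p^0$. This operator fixes $Q(p')$ for every prime $p'\neq p$. Now apply \eqref{trace} to $Q(p)$. For each point on the right hand side, the lattice $M$ in \eqref{pair} is stable under $\Z[i]$. These points therefore satisfy $X^3=1728$, and so they have order $2$. Hence $A_pQ(p)=0$ in $V$. Applying $1-A_p$ to the relation gives $c_pQ(p)=0$, and Proposition \ref{prop:nontorsion} shows that $c_p=0$.

We are left with $c_2Q(2)+c_3Q(3)=0$. By Lemma \ref{lem:23}, no character occurs in both points, and by Proposition \ref{prop:nontorsion} both are non-zero in $V$. Therefore $c_2=c_3=0$.

\end{document}
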